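\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\p}{\partial}

\begin{document}
\title[Critical thresholds with pressure and background]
{Sharp critical thresholds for outgoing pulses in the three-dimensional Euler-Poisson system with pressure and background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler-Poisson (EP) system with pressure and constant background is the basic fluid model for the electrons of a plasma. Its small irrotational solutions are global, while some large ones break down. We identify a critical threshold between these behaviors in three dimensions, for outgoing pulses that are short compared with the Debye length. Such data need not have any symmetry, and they are large in $H^s$ for $s>3/2$. The threshold is pointwise and involves the second derivative of the radial velocity. For a $\gamma$-law gas it reads $\p_r^2(u_0\cdot x/r)\le kc/(3(\gamma+1)\sigma)$, where $k$ is the forcing coefficient, $c$ the background and $\sigma$ the sound speed. Under this condition, sufficiently short pulses stay smooth for all time and scatter. The constant is optimal: a spherically symmetric pulse which exceeds it at one point breaks down if its rescaled radius is large. For small rescaled radius we obtain a different sharp threshold, of first order. The main difficulty is to control a large solution of a nonlocal quasilinear system for all time. We overcome it by reducing global regularity to a scalar equation on each ray, for which geometric spreading has a favorable sign.
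\end{abstract}
\maketitle

\section{Introduction}

The Euler-Poisson (EP) system with pressure and background is
\begin{subequations}\label{EP}
\begin{align}
&\rho_t+\nabla\cdot(\rho u)=0,\qquad x\in\R^3,\\
&u_t+(u\cdot\nabla)u+\rho^{-1}\nabla P(\rho)=-k\nabla\phi,\\
&-\Delta\phi=\rho-c.
\end{align}
\end{subequations}
It describes an electron gas moving through fixed ions of density $c>0$, and $k>0$ measures the repulsion. The pressure $P$ is smooth on $(0,\infty)$ with $P'>0$, and $\sigma=\sqrt{P'}$ is the sound speed. We assume genuine nonlinearity at the background state,
$$
\beta:=1+\frac{cP''(c)}{2P'(c)}>0 .
$$
For a $\gamma$-law gas, $\beta=(\gamma+1)/2$.

Convection steepens a wave, and the electric force makes it oscillate. A \textbf{critical threshold} is a condition on the initial data that decides which effect prevails. Data in the \textbf{subcritical region} give global smooth solutions, and data in the \textbf{supercritical region} give breakdown in finite time.

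The theory is well developed when $P=0$. Engelberg, Liu and Tadmor \cite{ELT01} found the one-dimensional threshold $|u_{0x}|<\sqrt{k(2\rho_0-c)}$; see also \cite{CKKT}. Spherically symmetric flows were studied in \cite{ELT01,WTB12,Tan21}. Bhatnagar and Liu \cite{BL} characterized their thresholds for $c=0$, and for $c>0$ in four dimensions under a periodicity assumption. In three dimensions with $c>0$, global spherically symmetric solutions are exceptional \cite{CS23,R23}. All these works use a closed ODE system along particle paths.

Pressure destroys this structure. Tadmor and Wei \cite{TW08} obtained thresholds in one dimension without background, and a criterion for one-dimensional time-periodic solutions with background is announced in \cite{R24}. The threshold problem with both pressure and background is singled out as open in \cite{BL}. The known results for \eqref{EP} lie on either side of it. Guo \cite{G98} proved that small irrotational data give global solutions, using the Klein-Gordon dispersion of the linearized system. His theorem was extended to non-neutral data in \cite{GMP13} and to lower dimensions in \cite{IP13,LW14,GHZ17}. Some classes of large data break down \cite{GT99,QZ}. Large global solutions exist if a strong damping is added \cite{CJ,PSX}. To our knowledge, no threshold has been identified for the undamped system in several dimensions.

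We consider outgoing pulses near a sphere, with arbitrary radial and angular shape. In units of the Debye length, a pulse has width $\e\ll1$ and radius $2R/\e$. Its Mach number is of order $\e^2$. In this regime steepening, dispersion and geometric spreading all act on the same time scale. Informally, our results are the following.
\begin{itemize}
\item An explicit upper bound on the second derivative of the radial velocity implies global regularity, for every $R$ and without symmetry. The bound is optimal. See Theorem \ref{thm:main}.
\item For each $R$, the fate of a pulse is governed by a scalar equation on each ray. See Theorem \ref{thm:red}.
\item As $R\to0$, the threshold turns into a condition on the first derivative, with a logarithmic factor. See Theorem \ref{thm:small}.
\end{itemize}
The results are asymptotic, in that $\e$ is small depending on $R$ and on the shape of the pulse. Actual breakdown is proved for spherically symmetric pulses. For other supercritical pulses we prove that the uniform gradient bound fails.

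The scalar equation is a spherical version of the reduced Ostrovsky equation $(v_\tau+vv_y)_y=v$, which Hunter \cite{H90} identified as a general model of short waves. The quantity which decides the threshold is
\begin{equation}\label{mdef}
m:=1-3v_{yy}.
\end{equation}
Its role for the reduced Ostrovsky equation was recognized by Grimshaw, Helfrich and Johnson \cite{GHJ12}, who argued that breaking occurs exactly when $m$ changes sign. Grimshaw and Pelinovsky \cite{GP14} proved global existence for $m>0$, as well as a conditional breaking result. We borrow \eqref{mdef} and two conserved integrals from these papers. In spherical geometry the two integrals are no longer conserved, and we show that they decay.

Finite-time approximation theorems for short pulses are proved in \cite{AR03,PS13}, and we use a low-frequency cutoff as in \cite{AR03}. Global short pulse solutions are known for some wave equations \cite{MPY,DLY} and for cubic semilinear Klein-Gordon equations \cite{SY}. There the conditions concern the structure of the nonlinearity and the power of the amplitude. Here the power is critical, and the outcome depends on the shape of the pulse. Our use of Lorentz boosts goes back to Klainerman \cite{K85}. A single boost was combined with Strichartz estimates, for small semilinear waves, in \cite{HN08}.

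\subsection{Roadmap of the proof}
The main steps are as follows.
\begin{itemize}
\item In the variables $\tau=\e t/2$ and $y=(|x|-t)/\e$, the leading part of the solution is $\e^2$ times a multiple of a profile $v$, which solves
$$
(v_\tau+vv_y+v/\tau)_y=v .
$$
\item Along the characteristics of this equation, with Jacobian $J$,
$$
(\tau J^3m)'=J^3 .
$$
So $m\ge0$ is preserved. It implies that $\tau v$ is bounded in all Sobolev spaces. If $m$ is negative somewhere and $R$ is large, then $v$ breaks.
\item The full solution is controlled by the time integral of a Lipschitz-type norm $B(t)$. This integral is not small. We bound its initial part by comparison with the profile.
\item For the remaining part we use the boost $L=t\p_j+x_j\p_t$, through
$$
t\,\p_jV=LV-x_j\p_tV .
$$
Here $V$ is a complex form of the unknown. We need $LV$ only in $L^2$, where a conservation law compensates for the nonlocality of the force. The last term is handled by a weighted Strichartz estimate which has exactly the scaling of the pulse.
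\item In spherical symmetry, an energy flux bound and a Riccati equation transfer the breaking of $v$ to \eqref{EP}.
\end{itemize}

\section{Main Results}\label{sec:main}

We measure density in units of $c$, velocity in units of $\sigma(c)$, and length in units of the Debye length $\lambda_D=\sigma(c)/\sqrt{kc}$. Then
$$
k=c=P'(1)=1,\qquad \beta=1+\tfrac12P''(1).
$$
Put $\kappa=1/(2\beta)$, $r=|x|$ and $\omega=x/r$.

Given $G\in C_c^\infty(\R\times\Sp)$ and $R>0$, we prescribe at time $t_0=2R/\e$ the data
\begin{equation}\label{data}
u_0=\nabla\psi_0,\quad \rho_0=1+\nabla\cdot(\psi_0\,\omega),\quad
\psi_0=\kappa\e^3G\Big(\frac{r-t_0}{\e},\omega\Big).
\end{equation}
They are neutral and irrotational. They are outgoing because $\rho_0-1$ and $u_0\cdot\omega$ agree to leading order. By the local theory of symmetric hyperbolic systems \cite{M84}, there is a unique maximal solution with $(\rho-1,u,\nabla\phi)\in C([t_0,T_\e);H^\infty)$ and $\rho>0$. If $T_\e<\infty$, then
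$$
\int_{t_0}^{T_\e}\|\nabla(\rho,u)\|_\infty\,dt=\infty,
$$
and this is what we mean by breakdown. We say that a global solution \emph{scatters} if $(\rho-1,u,\nabla\phi)$ approaches a solution of the linearized system in every $H^s$ as $t\to\infty$.

\begin{theorem}[Sharp threshold condition]\label{thm:main}
Consider \eqref{EP} with the data \eqref{data}, and the condition
\begin{equation}\label{CT}
\p_r^2(u_0\cdot\omega)\le\frac1{6\beta}\ \text{ everywhere},\qquad\text{that is,}\qquad 3\,\p_y^3G\le1 .
\end{equation}
1. {\bf Global-in-time existence.} Suppose that \eqref{CT} holds. For every $R>0$ there are $\e_0>0$ and $M<\infty$ such that, for $0<\e\le\e_0$, the solution is global, scatters, and satisfies
\begin{equation}\label{unif}
\int_{t_0}^\infty\|\nabla(\rho,u)\|_\infty\,dt\le M .
\end{equation}
2. {\bf Finite-time breakdown.} Suppose that \eqref{CT} fails at some point. There are $R_0,s_0>0$ such that, for every $R\ge R_0$,
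\begin{equation}\label{ampl}
\lim_{\e\to0}\int_{t_0}^{\min\{T_\e,\,t_0+s_0/\e\}}\|\nabla u\|_\infty\,dt=\infty .
\end{equation}
If moreover $G$ is independent of $\omega$, then $T_\e\le t_0+s_0/\e$ for all sufficiently small $\e$.
\end{theorem}

Thus, without symmetry, \eqref{CT} is necessary and sufficient for \eqref{unif} to hold at every $R$. In spherical symmetry it is necessary and sufficient for global existence at every $R$.

\begin{remark}
In the original units, \eqref{CT} reads
$$
\p_r^2(u_0\cdot\omega)\le\frac{kc}{6\beta\,\sigma(c)}.
$$
If the physical radius $r_0$ is kept fixed, then $\e\to0$ means $k\to\infty$, and the width and amplitude of the pulse are proportional to $1/k$. The radial derivative of $u_0\cdot\omega$ equals $R\sigma(c)G_{yy}/(\beta r_0)$. It is independent of $k$, and it is arbitrarily large when $R$ is large. In the normalized units $\|u_0\|_{H^s}\simeq\e^{3/2-s}$, so the small data theorems of \cite{G98,GMP13} do not apply.
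\end{remark}

Theorem \ref{thm:main} rests on a result for each fixed $R$. The \emph{profile} of the pulse is the solution $v(\tau,y,\omega)$ of
\begin{equation}\label{profile}
v_\tau+vv_y+\frac v\tau=\p_y^{-1}v,\qquad v(R,y,\omega)=G_y(y,\omega).
\end{equation}
Here $\p_y^{-1}$ is the Fourier multiplier $1/(i\xi)$, and $\omega$ is only a parameter. Let $[R,\tau_*)$ be the maximal interval on which $v$ is smooth.

\begin{theorem}[Reduction to the profile]\label{thm:red}
Let $G\in C_c^\infty(\R\times\Sp)$ and $R>0$.
\begin{enumerate}
\item We have $\liminf_{\e\to0}\e T_\e/2\ge\tau_*$.
\item If $G$ is independent of $\omega$ and $\tau_*<\infty$, then $\e T_\e/2\to\tau_*$.
\item If $G$ belongs to the set $\Sigma_R$ of Definition \ref{def:sigma}, then for small $\e$ the solution is global, scatters, and satisfies \eqref{unif} with $M$ independent of $\e$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{def:sigma}
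$G\in\Sigma_R$ if and only if $\tau_*=\infty$ and
$$
\sup_{\tau\ge R,\ \omega\in\Sp}\|\tau v(\tau,\cdot,\omega)\|_{H^3(\R)}<\infty .
$$
\end{definition}

The last result shows that $R$ must be large in the second part of Theorem \ref{thm:main}, and gives the threshold at the opposite end.

\begin{theorem}[Sharp threshold for small $R$]\label{thm:small}
Fix $G_1\in C_c^\infty(\R\times\Sp)$ and let $G=G_1/(R\ln(1/R))$. For all sufficiently small $R$ the following holds.
\begin{enumerate}
\item If $\min\p_y^2G_1>-1$, then $G\in\Sigma_R$. Hence the solution is global for small $\e$.
\item If $\min\p_y^2G_1<-1$, then $\tau_*<1$. Hence, if $G_1$ is independent of $\omega$, the solution breaks down for small $\e$.
\end{enumerate}
\end{theorem}

Section \ref{sec:prelim} reformulates the system and collects linear estimates. Section \ref{sec:profile} gives the basic properties of the profile equation. Section \ref{sec:apriori} contains the a priori estimates for the full system. Breakdown is treated in Section \ref{sec:blowup}. Section \ref{sec:global} establishes global existence and completes the proofs of Theorems \ref{thm:main} and \ref{thm:red}. Theorem \ref{thm:small} is proved in Section \ref{sec:small}, and Section \ref{sec:final} has closing comments.

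\section{Preliminary calculations}\label{sec:prelim}

Set $n=\rho-1$, $E=-\nabla\phi$, $U=(n,u,E)$ and $h(\rho)=\int_1^\rho P'(s)s^{-1}ds$. Let $\Q=\nabla\Delta^{-1}\nabla\cdot$ be the projection onto gradients. Then
\begin{equation}\label{sys}
n_t+\nabla\cdot(\rho u)=0,\quad u_t+u\cdot\nabla u+\nabla h(\rho)=E,\quad E_t+\Q(\rho u)=0,
\end{equation}
and the constraints $\Q u=u$, $\Q E=E$, $\nabla\cdot E=n$ are preserved. With $\Lambda=(1-\Delta)^{1/2}$ and $V=u+i\Lambda E$, the system becomes
\begin{equation}\label{Veq}
V_t+i\Lambda V=F:=-\nabla g-i\Lambda\Q(nu),\qquad g:=\tfrac12|u|^2+h(\rho)-n .
\end{equation}
Since $u$ and $E$ are gradients, \eqref{sys} also gives the conservation law
\begin{equation}\label{mom}
\begin{aligned}
&(nu)_t+\nabla\cdot\mathcal T=0,\\
&\mathcal T=\rho u\otimes u-E\otimes E+\Big(\frac{|E|^2-|u|^2}2+\int_0^nsh'(1+s)\,ds\Big)\mathbb I .
\end{aligned}
\end{equation}
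Note that $\mathcal T$ is at least quadratic in $U$.

Let $Z$ denote any of the fields $\e\p_i$ and $\Omega_{ij}=x_i\p_j-x_j\p_i$, and put
$$
\|f\|_{X^K}=\sum_{|\alpha|\le K}\|Z^\alpha f\|_2 .
$$
On vector fields the rotations $\Omega$ act as Lie derivatives, which differ from the componentwise action by constant matrices. They commute with the gradient, the divergence, $\Q$, radial Fourier multipliers, and multiplication by $r$. In particular $\|V\|_{X^K}\simeq\|U\|_{X^K}$.

We list some standard inequalities, whose constants are independent of $\e\le1$. The Sobolev inequalities on $\R^3$ and on spheres give
\begin{equation}\label{sob}
\begin{aligned}
&\|f\|_\infty\lesssim\e^{-3/2}\|f\|_{X^2},\\
&\|rf\|_\infty\lesssim\sum_{|\alpha|\le2}\|\Omega^\alpha f\|_2^{1/2}\|\nabla\Omega^\alpha f\|_2^{1/2}\lesssim\e^{-1/2}\|f\|_{X^3}.
\end{aligned}
\end{equation}
Hardy's inequality in Fourier space gives
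\begin{equation}\label{hardy}
\|r\Q f\|_2\lesssim\|rf\|_2 .
\end{equation}
The fields $Z$ are divergence free. Hence the usual proofs by integration by parts give $\|f\|_{X^K}^2\lesssim\|f\|_2\|f\|_{X^{2K}}$ and Moser's inequalities
\begin{equation}\label{moser}
\begin{aligned}
\|f_1f_2\|_{X^K}&\lesssim\|f_1\|_\infty\|f_2\|_{X^K}+\|f_1\|_{X^K}\|f_2\|_\infty,\\
\|[Z^\alpha,f_1]f_2\|_2&\lesssim\|Zf_1\|_\infty\|f_2\|_{X^{K-1}}+\|f_1\|_{X^K}\|f_2\|_\infty,\quad|\alpha|\le K,\\
\|\chi(f)\|_{X^K}&\lesssim\|f\|_{X^K}.
\end{aligned}
\end{equation}
In the last line $\chi$ is smooth, $\chi(0)=0$, and the constant depends on the range of $f$. Finally, each $Z$ generates a group of isometries of $L^\infty$, so Landau's inequality $\|Zf\|_\infty^2\le4\|f\|_\infty\|Z^2f\|_\infty$ holds. By iteration, if $t\ge1$ and $\|Z^\alpha f\|_\infty\le C_\alpha t^2$ for all $\alpha$, then
\begin{equation}\label{landau}
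\|Z^\alpha f\|_\infty\le C_{\alpha,\delta}\big(t^\delta\|f\|_\infty+t^{-10}\big)\qquad\text{for all $\alpha$ and all }\delta>0 .
\end{equation}

We write $O_j$ for $\e^j$ times a smooth function of $(\tau,y,\omega)$ whose derivatives and $y$-support are bounded uniformly in $\e$. It is evaluated at $\tau=\e t/2$, $y=(r-t)/\e$, with $\tau$ in a compact subset of $(0,\infty)$. On such functions,
\begin{equation}\label{rules}
\p_t=-\frac1\e\p_y+\frac\e2\p_\tau,\qquad\nabla=\frac\omega\e\p_y+\frac1r\nabla_\omega,\qquad\frac1r=\frac\e{2\tau}+O(\e^3).
\end{equation}
Since $dx=\e r^2dy\,d\omega$, we have $\|O_j\|_{X^K}\lesssim\e^{j-1/2}$.

\begin{lemma}\label{lem:data}
The data \eqref{data} satisfy, for all $K$ and $j=1,2,3$,
\begin{align*}
&\|U(t_0)\|_{X^K}\lesssim\e^{3/2},\qquad\|(x_j\Lambda+it_0\p_j)V(t_0)\|_2\lesssim\e^{3/2},\\
&\|U(t_0)-\kappa\e^2G_y\,(1,\omega,0)\|_2\lesssim\e^{5/2}.
\end{align*}
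\end{lemma}

\begin{proof}
We have $\psi_0=O_3$, $E_0=\Q(\psi_0\omega)$ and $(n_0,u_0)=\kappa\e^2G_y(1,\omega)+O_4$. This proves the first and third bounds. For the second, write
$$
(x_j\Lambda+it_0\p_j)V(t_0)=\Lambda(x_ju_0-t_0\p_jE_0)+[x_j,\Lambda]u_0+i\big(x_jE_0+t_0\p_ju_0-x_j\nabla n_0\big).
$$
The commutator is bounded on $L^2$, and $\|x_jE_0\|_2\lesssim\e^{3/2}$ by \eqref{hardy}. By \eqref{rules},
\begin{align*}
t_0\p_ju_0-x_j\nabla n_0&=(t_0-r)\,\omega_j\omega\,\p_r^2\psi_0+O_2=O_2,\\
x_ju_0-t_0\p_jE_0&=\Q\big[\nabla(x_j\psi_0)-t_0\p_j(\psi_0\omega)\big]-\psi_0e_j=\Q O_3+O_3 .
\end{align*}
As $\|\Lambda O_3\|_2\lesssim\e^{3/2}$, the proof is complete.
\end{proof}

The norms $\|U\|_{X^K}$ are locally bounded on $[t_0,T_\e)$, as one sees by differentiating the family of rotated solutions with respect to the rotation. By \eqref{sob}, \eqref{hardy} and Duhamel's formula, so are the norms $\|xV\|_{H^s}$. This justifies the computations of Section \ref{sec:apriori}.

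Let $\Pi_\lambda$, $\lambda=1,2,4,\dots$, be radial Littlewood-Paley projections to $\{\langle\xi\rangle\simeq\lambda\}$, with $\sum\Pi_\lambda=1$.

\begin{lemma}\label{lem:str}
Suppose that $\hat f$ is supported in $\{\langle\xi\rangle\simeq\lambda\}\subset\R^3$. Then
\begin{align}
\|e^{-it\Lambda}f\|_{L^5_tL^\infty_x}&\lesssim\lambda^{3/2}\|f\|_2,\label{str1}\\
\|r\,e^{-it\Lambda}f\|_{L^5_tL^\infty_x}&\lesssim\lambda^{7/10}\sum_{|\alpha|\le3}\|\Omega^\alpha f\|_2,\label{str2}\\
\|e^{-it\Lambda}f\|_p&\lesssim|t|^{-3/2+3/p}\|\langle x\rangle f\|_2\qquad\text{if }\lambda=1,\ 2\le p<6.\label{disp}
\end{align}
For functions on $\R$,
\begin{equation}\label{str3}
\|e^{\tau\p_y^{-1}}f\|_{L^5_\tau L^\infty_y}\lesssim\|f\|_{H^1}.
\end{equation}
\end{lemma}

\begin{proof}
If a frequency-localized group has a kernel bounded by $\mathcal K(t)$, then the $TT^*$ argument and Young's inequality bound its norm from $L^2$ to $L^5_tL^\infty$ by $C\|\mathcal K\|_{L^{5/2}}^{1/2}$. For $e^{-it\Lambda}$ on $\R^3$, stationary phase gives $\mathcal K\lesssim\min\{\lambda^3,\lambda^{5/2}|t|^{-3/2}\}$. This proves \eqref{str1}. It also proves \eqref{disp}, by interpolation and $\|f\|_{p'}\lesssim\|\langle x\rangle f\|_2$.

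On $\R$, the phase $\langle\xi\rangle$ on $\{\langle\xi\rangle\simeq\lambda\}$ has second derivative of size $\lambda^{-3}$. So does the phase $1/\xi$ on $\{|\xi|\simeq\lambda\}$, for any $\lambda>0$. By van der Corput's lemma, $\mathcal K\lesssim\lambda(1+|t|/\lambda)^{-1/2}$, so the norm is $O(\lambda^{7/10})$ in both cases. Summation over dyadic $\lambda>0$ proves \eqref{str3}.

For \eqref{str2}, use polar coordinates in Fourier space:
$$
e^{-it\Lambda}f(x)=\int_{\Sp}\varphi_z(t,x\cdot\theta,\theta)\,d\theta,\qquad
\varphi(t,z,\theta)=C\int_0^\infty e^{isz-it\langle s\rangle}\hat f(s\theta)\,s\,ds .
$$
Let $\vartheta$ be the angle between $\theta$ and $x$. Then
$$
r\sin\vartheta\;\varphi_z(t,r\cos\vartheta,\theta)=-\frac d{d\vartheta}\big[\varphi(t,r\cos\vartheta,\theta)\big]+(\p_\vartheta\varphi)(t,r\cos\vartheta,\theta).
$$
Integrating, and using $H^3(\Sp)\subset C^1(\Sp)$, we find
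$$
\|r\,e^{-it\Lambda}f\|_\infty\lesssim\sum_{|\alpha|\le3}\|\Omega^\alpha\varphi(t)\|_{L^2_\theta L^\infty_z}.
$$
Now apply Minkowski's inequality, the one-dimensional estimate for each $\theta$, and Plancherel's theorem.
\end{proof}

\section{The profile equation}\label{sec:profile}

In terms of $w=\tau v$, equation \eqref{profile} is
\begin{equation}\label{weq}
w_\tau+\tau^{-1}ww_y=\p_y^{-1}w .
\end{equation}
The multiplier $\p_y^{-1}$ is skew-adjoint, so local well-posedness in $H^\infty(\R\times\Sp)$ follows from the energy method as for the Burgers equation; compare \cite{SSK10}. The primitive $\zeta=\p_y^{-1}w$ is continuous in $\tau$ with values in $H^\infty$, because
\begin{equation}\label{zeta}
\zeta(\tau)=e^{(\tau-R)\p_y^{-1}}RG-\int_R^\tau e^{(\tau-s)\p_y^{-1}}\frac{w^2(s)}{2s}\,ds .
\end{equation}
Hence $w\in C^1([R,\tau_*);H^\infty)$. For each $\omega$, the norm $\|w\|_{L^2_y}$ is conserved, and
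\begin{equation}\label{wenergy}
\frac d{d\tau}\|w\|_{H^s_y}\le C_s\|v_y\|_{L^\infty_y}\|w\|_{H^s_y}.
\end{equation}
An angular derivative $f=\Omega^\alpha w$, $|\alpha|\ge1$, solves the linear equation
\begin{equation}\label{ang}
f_\tau-\p_y^{-1}f=-\tau^{-1}\p_y\Big(wf+\frac12\sum\Omega^{\alpha'}w\,\Omega^{\alpha''}w\Big),
\end{equation}
where the sum contains only terms with $|\alpha'|,|\alpha''|<|\alpha|$. Therefore
\begin{equation}\label{cont}
\tau_*<\infty\quad\Longrightarrow\quad\sup_\omega\int_R^{\tau_*}\|v_y\|_{L^\infty_y}\,d\tau=\infty .
\end{equation}

Fix $\omega$. Let $Y(\tau,\eta)$ be the characteristic $Y'=v$, $Y(R)=\eta$, where the prime denotes $\p_\tau+v\p_y$. Put $J=\p_\eta Y$ and $z=v_y$, and recall $m$ from \eqref{mdef}. Differentiating \eqref{profile} once and twice in $y$, we obtain
\begin{equation}\label{odes}
J'=zJ,\qquad z'=-z^2-\frac z\tau+v,\qquad m'=-3zm+\frac{1-m}\tau .
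\end{equation}
Thus $(\tau J^3m)'=J^3$, that is,
\begin{equation}\label{key}
\tau J^3m=R\,m(R)+\int_R^\tau J^3\,ds .
\end{equation}

\begin{lemma}\label{lem:profile}
The profile has the following properties.
\begin{enumerate}
\item If $\tau_*<\infty$, then $v$ is bounded on $[R,\tau_*)\times\R\times\Sp$, while $v_y$ is unbounded below as $\tau\to\tau_*$.
\item If $G=0$ for $y\ge y_+$, then $v=0$ for $y\ge y_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
From \eqref{zeta} and $w'=\zeta$, for each $\omega$,
\begin{equation}\label{supb}
\begin{aligned}
\|\zeta(\tau)\|_2&\le\|\zeta(R)\|_2+\int_R^\tau\|w\|_2\|w\|_\infty\frac{ds}s,\\
\|w(\tau)\|_\infty&\le\|w(R)\|_\infty+\int_R^\tau\big(\|\zeta\|_2+\|w\|_2\big)\,ds .
\end{aligned}
\end{equation}
By Gronwall's lemma $v$ is bounded on bounded time intervals. Then $z$ is bounded above by \eqref{odes}, and the first assertion follows from \eqref{cont}.

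For the second, use $(w^2)_\tau+(\frac23vw^2)_y=(\zeta^2)_y$. If $\bar y(\tau)$ solves $d\bar y/d\tau=\frac23v(\tau,\bar y)$ with $\bar y(R)=y_+$, then
$$
\frac d{d\tau}\int_{\bar y}^\infty w^2dy=-\zeta^2(\tau,\bar y)\le0 .
$$
Hence $v=0$ for $y\ge\bar y(\tau)$, and so $\bar y\equiv y_+$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

Our control parameter is
$$
B(t)=\e^{-1}\sum_{|\alpha|\le1}\|Z^\alpha U(t)\|_\infty,
$$
which dominates $\|\nabla U\|_\infty$. Throughout this section $\e\le\min\{1,R\}$ is small, $t^*<T_\e$, $t\in[t_0,t^*]$, and we assume
\begin{equation}\label{boot}
\int_{t_0}^{t^*}B\,dt\le M .
\end{equation}
The number $M$ is not small, so we distinguish two kinds of constants. Those implied by $\lesssim$ may depend on $M,G,R,P$, but not on $\e$ or $t^*$. Those denoted by $C_0$ depend only on $P$. Note that $\e^{-1}\lesssim t$. By the continuity equation and \eqref{boot}, $\rho$ stays in a compact subset of $(0,\infty)$ determined by $M$.

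\begin{lemma}\label{lem:lin}
Let $\tilde U=(\tilde n,\tilde u,\tilde E)$ satisfy $\Q\tilde E=\tilde E$ and
\begin{equation}\label{lin}
\begin{aligned}
&\tilde n_t+u\cdot\nabla\tilde n+\rho\nabla\cdot\tilde u=f_1,\\
&\tilde u_t+u\cdot\nabla\tilde u+h'(\rho)\nabla\tilde n-\tilde E=f_2,\qquad\tilde E_t+\Q\tilde u=f_3 .
\end{aligned}
\end{equation}
Then $\|\tilde U(t)\|_2\lesssim\|\tilde U(t_0)\|_2+\int_{t_0}^t\|f\|_2\,ds$.
\end{lemma}

\begin{proof}
Differentiate $\mathcal E=\int h'(\rho)\tilde n^2+\rho|\tilde u|^2+|\tilde E|^2$ and integrate by parts. The electric terms leave only $2\int n\,\tilde u\cdot\tilde E$. Hence $d\mathcal E/dt\lesssim B\mathcal E+\|f\|_2\mathcal E^{1/2}$, and we use \eqref{boot}.
\end{proof}

By \eqref{moser}, with a constant that depends only on $K$, $P$ and the range of $\rho$,
\begin{equation}\label{Fb}
\|F\|_{X^K}\le CB\|U\|_{X^{K+1}} .
\end{equation}

\begin{lemma}\label{lem:high}
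For every $K$,
$$
\|U\|_{X^K}\lesssim\e^{3/2},\qquad\|F\|_{X^K}\lesssim B\e^{3/2},\qquad\|rF\|_2\lesssim\e^{3/2}.
$$
\end{lemma}

\begin{proof}
For $|\alpha|\le K$, the function $Z^\alpha U$ solves \eqref{lin}. The sources $f_1,f_2$ are commutators of $Z^\alpha$ with $u$, $n$ or $h'(\rho)-1$, applied to $\nabla U=\e^{-1}(\e\nabla U)$, and $f_3=-\Q Z^\alpha(nu)$. By \eqref{moser}, $\|f\|_2\lesssim B\|U\|_{X^K}$. Lemmas \ref{lem:data} and \ref{lem:lin} and Gronwall's lemma give the first bound, and \eqref{Fb} gives the second. By \eqref{sob}, $\e B\lesssim1$ and $\|rU\|_\infty\lesssim\e$. Hence by \eqref{hardy},
\[
\|rF\|_2\lesssim\|rU\|_\infty\|U\|_{H^1}+\|U\|_\infty\|U\|_2\lesssim\e^{3/2}.\qedhere
\]
\end{proof}

The next lemma says that the solution remains outgoing. Fix $j$ and let $L=t\p_j+x_j\p_t$. We write $V_\lambda=\Pi_\lambda V$ and $F_\lambda=\Pi_\lambda F$.

\begin{lemma}\label{lem:boost}
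We have $\|LV\|_2\lesssim\e^{3/2}$. Moreover,
\begin{align}
\|LV_\lambda\|_{L^5([t_0,t^*];L^\infty)}&\lesssim(\e\lambda)^{3/2}(1+\e\lambda),\label{LVstr}\\
\|V_1\|_p&\lesssim\e^{3/2}t^{-3/2+3/p},\qquad2\le p<6.\label{lowp}
\end{align}
\end{lemma}

\begin{proof}
In this proof $\mathcal N$ denotes any function with $\|\mathcal N\|_2\lesssim B\e^{3/2}$. From \eqref{sys} and Lemma \ref{lem:high},
$$
\|(n_t,u_t)\|_\infty\lesssim B,\qquad\|u_t\|_2\lesssim\e^{1/2},\qquad\|E_t\|_{X^1}\lesssim\e^{3/2}.
$$
So $g_t$, $(nu)_t$, $\mathcal T$ and $F$ are all of type $\mathcal N$. Put $W=LV$. By \eqref{Veq},
\begin{equation}\label{WJ}
W=-i(x_j\Lambda+it\p_j)V+x_jF .
\end{equation}
Thus $\|W(t_0)\|_2\lesssim\e^{3/2}$.

\emph{Step 1: the equation for $W$.} Since $[x_j,\Lambda]=\p_j\Lambda^{-1}$,
\begin{align*}
(\p_t+i\Lambda)W&=LF-i\p_j\Lambda^{-1}F\\
&=-\nabla Lg-i\Lambda\Q L(nu)+g_te_j-i[x_j,\Lambda\Q](nu)_t-i\p_j\Lambda^{-1}F .
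\end{align*}
The symbol of $[x_j,\Lambda\Q]$ is $O(1+|\xi|^{-1})$. Its singularity is removed by \eqref{mom}:
$$
\|[x_j,\Lambda\Q](nu)_t\|_2\lesssim\|(nu)_t\|_2+\|\mathcal T\|_2 .
$$
Therefore
\begin{equation}\label{Weq}
(\p_t+i\Lambda)W=-\nabla\big(u\cdot Lu+(h'(\rho)-1)Ln\big)-i\Lambda\Q(nLu+uLn)+\mathcal N .
\end{equation}
Applying $1-\Q$ removes the two main terms, so $\|(1-\Q)W\|_2\lesssim\e^{3/2}$.

\emph{Step 2: the energy estimate.} Define real gradient fields $\tilde u,\tilde E$ by $\Q W=\tilde u+i\Lambda\tilde E$, and let $\tilde n=\nabla\cdot\tilde E$. Since $W=Lu+i\Lambda(LE+\p_j\Lambda^{-2}E_t)$,
$$
Lu-\tilde u=(1-\Q)\operatorname{Re}W,\qquad Ln-\tilde n=-\p_tE_j-\p_j\Lambda^{-2}\nabla\cdot E_t .
$$
The first difference is divergence free, and its curl is $e_j\times u_t$. Hence both differences are $O(\e^{3/2})$ in $L^2$, and their gradients are $O(\e^{1/2})$ in $L^2$. As $\|U\|_\infty\le\e B$, we may replace $(Ln,Lu)$ by $(\tilde n,\tilde u)$ in \eqref{Weq}. Apply $\Q$ and take real and imaginary parts:
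$$
\tilde u_t+\nabla\big(u\cdot\tilde u+h'(\rho)\tilde n\big)=\tilde E+\mathcal N,\qquad
\tilde E_t+\Q(\rho\tilde u+u\tilde n)=\Lambda^{-1}\mathcal N .
$$
The divergence of the second equation is $\tilde n_t+\nabla\cdot(\rho\tilde u+u\tilde n)=\mathcal N$. Because $\tilde u$ is a gradient, $\nabla(u\cdot\tilde u)=u\cdot\nabla\tilde u+O(|\nabla u||\tilde u|)$. Thus $\tilde U$ solves \eqref{lin} with $\|f\|_2\lesssim B(\|\tilde U\|_2+\e^{3/2})$. Lemma \ref{lem:lin} gives
$$
\|W\|_2+\|(Ln,Lu)\|_2\lesssim\e^{3/2}.
$$

\emph{Step 3: dispersion.} We have $LV_\lambda=\Pi_\lambda W+[x_j,\Pi_\lambda]V_t$, and the commutator is a multiplier of size $\lambda^{-1}$ supported in $\{\langle\xi\rangle\simeq\lambda\}$. Also $\|\Lambda^{-1}V_t\|_2\lesssim\e^{3/2}$ and $\Lambda^{-1}F_t=\mathcal N$. So by \eqref{Weq},
$$
\|LV_\lambda\|_2\lesssim\e^{3/2},\qquad\|(\p_t+i\Lambda)LV_\lambda\|_2\lesssim(1+\e\lambda)B\e^{3/2}.
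$$
Duhamel's formula and \eqref{str1} give \eqref{LVstr}. Finally, $x_j\Lambda+it\p_j=e^{-it\Lambda}x_je^{it\Lambda}\Lambda$. Hence \eqref{WJ} implies $\|\langle x\rangle e^{it\Lambda}V_1\|_2\lesssim\e^{3/2}$, and \eqref{lowp} follows from \eqref{disp}.
\end{proof}

We can now estimate $B$. The point of the next proposition is that $M$ enters the constants only through a term that vanishes with $\e$.

\begin{proposition}\label{prop:decay}
There are nonnegative functions $S,B_1$ on $[t_0,t^*]$ such that
\begin{equation}\label{split}
B\le C_0\frac St+B_1,\qquad\int_{t_0}^{t^*}B_1\,dt\lesssim\e^{1/400},\qquad S\le C_0\e^{-3/2}\|U\|_{X^5},
\end{equation}
and, for $t_0\le t_1\le t_2\le t^*$,
\begin{equation}\label{Sint}
\int_{t_1}^{t_2}\frac St\,dt\le C_0(\e t_1)^{-1/5}\e^{-3/2}\Big(\|U(t_1)\|_{X^6}+\int_{t_1}^{t_2}\|F\|_{X^6}\,dt\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\|f\|_*=\sum_{|\alpha|\le1}\|\Omega^\alpha f\|_\infty$ and $\nu_\lambda=(1+\e\lambda)/(\e\lambda)$. Define
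\begin{align*}
&b_\lambda=\nu_\lambda\|\nabla V_\lambda\|_*,\qquad S_\lambda=\nu_\lambda\|r\Lambda V_\lambda\|_*,\qquad S=\sum_\lambda S_\lambda,\\
&d_\lambda=t^{-1}\nu_\lambda\big(\|LV_\lambda\|_*+\|rF_\lambda\|_*\big),
\end{align*}
where a sum over the three boosts is understood. The identity
$$
t\,\p_jV_\lambda=LV_\lambda+ix_j\Lambda V_\lambda-x_jF_\lambda
$$
gives $b_\lambda\le C_0(S_\lambda/t+d_\lambda)$. The components of $U$ are obtained from $\operatorname{Re}V$ and $\operatorname{Im}V$ by smooth multipliers of order at most zero. So Bernstein's inequalities give
\begin{equation}\label{Bdec}
B\le C_0\Big(\sum_{\lambda\ge2}b_\lambda+B_{\rm low}\Big),\qquad B_{\rm low}=\e^{-1}\sum_{|\alpha|\le1}\|Z^\alpha V_1\|_\infty .
\end{equation}

\emph{The main term.} By \eqref{sob},
$$
S_\lambda\le C_0\frac{(\e\lambda)^{1/2}}{1+\e\lambda}\,\e^{-3/2}\|V\|_{X^5}.
$$
By \eqref{str2} and Duhamel's formula,
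$$
\|S_\lambda\|_{L^5(t_1,t_2)}\le C_0\,\e^{-1/5}\frac{(\e\lambda)^{7/10}}{1+\e\lambda}\,\e^{-3/2}\Big(\|V(t_1)\|_{X^6}+\int_{t_1}^{t_2}\|F\|_{X^6}\,dt\Big).
$$
Summation in $\lambda$ and H\"older's inequality prove both claims about $S$.

\emph{The terms $d_\lambda$.} We claim that
\begin{equation}\label{dsum}
\int_{t_0}^{t^*}t^{1/20}\sum_\lambda d_\lambda\,dt\lesssim1 .
\end{equation}
By \eqref{sob} and Lemma \ref{lem:high}, $\nu_\lambda\|rF_\lambda\|_*\lesssim\e^{-1}\lambda^{-1/2}\|F\|_{X^4}\lesssim\lambda^{-1/2}B$. Its contribution is bounded by \eqref{boot}. The same two results give the crude bounds $\|Z^\alpha LV_\lambda\|_\infty\lesssim t/\e\lesssim t^2$, uniformly in $\lambda$. Hence by Bernstein's inequality and \eqref{landau},
$$
(1+\e\lambda)^3\|LV_\lambda\|_*\lesssim\sum_{|\alpha|\le4}\|Z^\alpha LV_\lambda\|_\infty\lesssim t^{1/10}\|LV_\lambda\|_\infty+t^{-10}.
$$
Since $t^{-17/20}\in L^{5/4}(1,\infty)$, estimate \eqref{LVstr} bounds the contribution of these terms to \eqref{dsum} by a multiple of
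$$
\sum_\lambda\Big(\frac{(\e\lambda)^{1/2}}{1+\e\lambda}+\frac1\lambda\Big)\lesssim1 .
$$

\emph{Low frequencies.} The $L^5$ bound above gives $\|S_1\|_{L^5(t_0,t^*)}\lesssim1$. With \eqref{dsum}, this yields $\int t^{1/20}b_1\,dt\lesssim1$. Averaging over balls of radius $t^{1/40}$, and using \eqref{lowp} with $p$ close to $6$, we get
$$
\e^{-1}\|V_1\|_\infty\lesssim t^{1/40}b_1+\e^{-1}t^{-3/(40p)}\|V_1\|_p\lesssim t^{1/40}b_1+t^{-1-1/100}.
$$
By \eqref{landau} with $\delta=1/400$, it follows that $\int t^{1/400}B_{\rm low}\,dt\lesssim1$.

In view of \eqref{Bdec} we take $B_1=C_0(\sum d_\lambda+B_{\rm low})$. Then $\int B_1\,dt\lesssim t_0^{-1/400}\lesssim\e^{1/400}$.
\end{proof}

Next we compare the solution with its profile.

\begin{proposition}\label{prop:approx}
Fix $M$ and $\tau_1\in(R,\tau_*)$. As $\e\to0$, the following hold uniformly for $t^*$ satisfying \eqref{boot} and $t_0\le t\le\min\{t^*,2\tau_1/\e\}$:
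\begin{align}
&\e^{-3/2}\|U(t)\|_{X^7}\le C_0\|w(\tau)\|_{H^7(\R\times\Sp)}+o(1),\qquad\|n(t)\|_\infty=o(1),\label{app1}\\
&\sup_{r\ge t/2}\big|(\e\p_r)^i\big[\e^{-2}U-\kappa v\,(1,\omega,0)\big]\big|=o(1),\qquad i=0,1.\label{app2}
\end{align}
\end{proposition}

\begin{proof}
Constants in this proof may also depend on $\tau_1$. Given $\delta\in(0,1)$, choose a smooth $\Phi(\tau,y,\omega)$, compactly supported in $y$, with
$$
\|\Phi_y-\p_y^{-1}v\|_{H^{15}}+\|\Phi_{yy\tau}-v_\tau\|_{L^2}\le\delta\qquad\text{on }[R,\tau_1].
$$
To construct it, remove from $v$ the frequencies in a small neighborhood of zero, apply $\p_y^{-2}$, cut off at large $|y|$, and mollify in $\tau$. Put $\bar v=\Phi_{yy}$. Then
$$
\mathcal R:=\bar v_\tau+\bar v\bar v_y+\bar v/\tau-\Phi_y\qquad\text{satisfies}\qquad\|\mathcal R\|_{L^2}\lesssim\delta .
$$
Define $\bar U=(\bar n,\bar u,\bar E)$ by
\begin{align*}
&\bar n=\kappa\e^2\bar v,\qquad\bar u=\kappa\e^3\nabla\Phi_y+\kappa\e^4v_1\omega,\qquad\bar E=\kappa\e^4\nabla\Phi,\\
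&v_1=-\tfrac12\Phi_{y\tau}-\Phi_y/\tau-\kappa\bar v^2,
\end{align*}
where $\nabla$ is the gradient in $x$. Let $\bar\rho=1+\bar n$. By \eqref{rules},
\begin{align*}
\bar n_t+\nabla\cdot(\bar\rho\bar u)&=\kappa\e^3\big[\tfrac12\bar v_\tau+\bar v/\tau+\kappa(\bar v^2)_y+\p_yv_1\big]+O_5=O_5,\\
\bar E_t+\Q(\bar\rho\bar u)&=O_4+\Q O_4 .
\end{align*}
In the momentum equation the terms of order $\e$ cancel. So do the two tangential terms $\pm\kappa\e^3\nabla_\omega\bar v/(2\tau)$. Since $3+h''(1)=2\beta=1/\kappa$, what remains is
\begin{align*}
&\bar u_t+\bar u\cdot\nabla\bar u+\nabla h(\bar\rho)-\bar E\\
&\qquad=\kappa\e^3\omega\big[\tfrac12\bar v_\tau-\p_yv_1+\kappa(1+h''(1))\bar v\bar v_y-\Phi_y\big]+O_5=\kappa\e^3\mathcal R\,\omega+O_5 .
\end{align*}
The terms $O_j$ depend on $\delta$. For $\e$ small depending on $\delta$ we have $\|\bar U\|_{W^{1,\infty}}\lesssim\e$. Hence $\tilde U=U-\bar U$ solves \eqref{lin} with
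$$
\|f\|_2\lesssim(B+\e)\|\tilde U\|_2+\delta\e^{5/2}.
$$
The time interval has length $O(1/\e)$, so Lemmas \ref{lem:data} and \ref{lem:lin} give $\|\tilde U\|_2\lesssim\delta\e^{3/2}$. Next, for $K\le14$,
$$
\e^{-3/2}\|\bar U\|_{X^K}\le C_0\|\tau\bar v\|_{H^K(\R\times\Sp)}+o(1).
$$
With Lemma \ref{lem:high} this gives $\|\tilde U\|_{X^{14}}\lesssim\e^{3/2}$. By interpolation, $\|\tilde U\|_{X^7}\lesssim\delta^{1/2}\e^{3/2}$. By \eqref{sob}, $\|\tilde U\|_\infty\lesssim\delta^{1/2}$, and $|\tilde U|+\e|\nabla\tilde U|\lesssim\delta^{1/2}\e^2$ for $r\ge t/2$. The implied constants are independent of $\delta$, which is arbitrary. The proposition follows.
\end{proof}

\begin{corollary}\label{cor:finite}
Let $\tau_1\in(R,\tau_*)$. For small $\e$ we have $T_\e>2\tau_1/\e$, and \eqref{app1}, \eqref{app2} hold on $[t_0,2\tau_1/\e]$.
\end{corollary}

\begin{proof}
Let $A_*=1+\sup_{[R,\tau_1]}\|w\|_{H^7}$. If \eqref{boot} holds with $t^*\le2\tau_1/\e$, then \eqref{split} and \eqref{app1} give
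$$
\int_{t_0}^{t^*}B\,dt\le C_0A_*\ln(\tau_1/R)+1
$$
for $\e$ small depending on $M$. Choose $M$ larger than the right-hand side and argue by continuity.
\end{proof}

\section{Blow up of solutions}\label{sec:blowup}

We first show that the profile breaks when the threshold is exceeded. The idea is that no characteristic can overtake the front of the pulse. This bounds $\int z^2d\tau$ along each characteristic, whereas $m<0$ keeps the values of $z$ on two characteristics apart.

\begin{proposition}\label{prop:break}
If $3\p_y^3G>1$ at some point, then there are $R_0$ and $s_1$ such that $\tau_*\le R+s_1+1$ for all $R\ge R_0$.
\end{proposition}

\begin{proof}
Fix $\omega$, $\theta>0$ and an interval $[y_1,y_2]$ on which $1-3\p_y^3G\le-2\theta$. Let $R\ge1$, and suppose that $\tau_*>R+s_1+1$.

Consider a characteristic with $\eta\in[y_1,y_2]$, and let $\hat z=z+1/(2\tau)$. By \eqref{odes}, $\hat z'\le-\hat z^2+Y'$. By Lemma \ref{lem:profile}, $Y\le y_+$. Hence
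$$
\hat z(\tau)\le-I(\tau),\qquad I(\tau):=\int_R^\tau\hat z^2ds-C_1,
$$
with $C_1=\max|G_{yy}|+1+y_+-y_1$. Where $I>0$ we have $I'\ge I^2$. Since $I$ is finite on $[R,R+s_1+1]$, it follows that $I(R+s_1)\le1$. So, with $C_2$ depending only on $G$,
\begin{equation}\label{z2}
\int_R^{R+s_1}z^2d\tau\le C_2,\qquad J\le e^{\sqrt{C_2s_1}}\quad\text{on }[R,R+s_1].
\end{equation}
If $\theta R\ge\theta s_1+s_1e^{3\sqrt{C_2s_1}}$, then \eqref{key} gives $J^3m\le-\theta$ on this interval. Therefore
\begin{align*}
z|_{\eta=y_2}-z|_{\eta=y_1}&=\frac13\int_{y_1}^{y_2}(1-m)J\,d\eta\\
&\ge\frac13\int_{y_1}^{y_2}\big(J+\theta J^{-2}\big)d\eta\ge d:=\frac{\theta^{1/3}(y_2-y_1)}3 .
\end{align*}
By \eqref{z2}, $d^2s_1\le4C_2$. We reach a contradiction by choosing first $s_1>4C_2/d^2$ and then $R_0$.
\end{proof}

Convergence to a profile that breaks does not by itself imply breakdown. In spherical symmetry we supply the missing step by the Riccati argument of Lax \cite{L64}.

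\begin{proposition}\label{prop:radial}
If $G$ is independent of $\omega$ and $\tau_*<\infty$, then $\limsup_{\e\to0}\e T_\e/2\le\tau_*$.
\end{proposition}

\begin{proof}
Here $u$ and $E$ denote radial components. Introduce
$$
a=u+\int_1^\rho\frac{\sigma(s)}s\,ds,\qquad b=u-\int_1^\rho\frac{\sigma(s)}s\,ds,\qquad D_\pm=\p_t+(u\pm\sigma)\p_r .
$$
Regard $\mu=u+\sigma$ and $\Gamma=2\sigma u$ as functions of $(a,b)$. Then
\begin{equation}\label{riem}
D_+a=E-\frac\Gamma r,\quad D_-b=E+\frac\Gamma r,\quad E_t=-\rho u,\quad E_r=n-\frac{2E}r,
\end{equation}
and $\mu_a(0,0)=\beta/2$.

Let $0<\theta\le\min\{1,R/8\}$ be small and let $A$ be large. By Lemma \ref{lem:profile} there are $\tau_1\in(R,\tau_*)$ and $y_1$ with $v_y(\tau_1,y_1)\le-A$. Put
$$
t_1=2\tau_1/\e,\qquad r_1=t_1+\e y_1,\qquad t_2=t_1+\theta/\e .
$$
We show that $T_\e\le t_2$ for small $\e$. This suffices, because $\theta$ can be arbitrarily small. Suppose instead that $T_\e>t_2$, and consider
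$$
\mathcal D=\{t_1\le t\le t_2,\ |r-r_1|\le4\theta/\e-2(t-t_1)\}.
$$
On $\mathcal D$ we have $t_1/2\le r\le C/\e$. Since $v$ is bounded up to $\tau_*$, Corollary \ref{cor:finite} gives, for small $\e$,
$$
|a|,|b|,|E|\le A_1\e^2\ \text{ on }\mathcal D\cap\{t=t_1\},\qquad a_r(t_1,r_1)\le-\tfrac32\kappa A\e,
$$
where $A_1$ is independent of $A$. The constants $C$ below are independent of $A$, $\theta$ and $\e$.

\emph{Step 1: the amplitude stays of order $\e^2$.} Assume that $|a|,|b|\le2A_1\e^2$ on $\mathcal D$ up to some time. Until then, backward characteristics of both families remain in $\mathcal D$. The energy density and flux
$$
\mathfrak e=\tfrac12\rho u^2+\int_1^\rho h(s)\,ds+\tfrac12E^2\ge0,\qquad\mathfrak f=\rho u\big(\tfrac12u^2+h\big)
$$
satisfy $(r^2\mathfrak e)_t+(r^2\mathfrak f)_r=0$, and the total energy is at most $C\e^3$. The energy inside a characteristic of speed $u\pm\sigma$ changes at the rate $\pm r^2[(\sigma\pm u)\mathfrak e\mp\mathfrak f]$. Moreover,
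$$
(\sigma\pm u)\mathfrak e\mp\mathfrak f\ge\tfrac12(u\mp n)^2+\tfrac14E^2-C\e^6 .
$$
So along each characteristic in $\mathcal D$ we have $\int r^2E^2dt\le C\e^3$, and hence $\int|E|\,dt\le C\theta^{1/2}\e^2$. By \eqref{riem},
$$
|a|,|b|\le(A_1+C\theta^{1/2})\e^2 .
$$
For small $\theta$ this improves the assumption, which therefore holds on all of $\mathcal D$. From \eqref{riem} we then get $|E|\le C\e$, $|E_r|\le C\e^2$ and $|D_+a|+|D_-b|\le C\e$ on $\mathcal D$.

\emph{Step 2: the Riccati equation.} Differentiating the first equation in \eqref{riem},
$$
D_+a_r=-\mu_aa_r^2-\mu_ba_rb_r-\frac{\Gamma_aa_r+\Gamma_bb_r}r+O(\e^2).
$$
To remove $b_r$, note that $2\sigma b_r=D_+b+O(\e)$, and define
$$
\chi_1(a,b)=\int_0^b\frac{\mu_b}{2\sigma}\,db',\qquad\chi_2(a,b)=\int_0^b\frac{e^{\chi_1}\Gamma_b}{2\sigma}\,db' .
$$
Both functions are $O(\e^2)$, and
$$
\mu_bb_r=D_+\chi_1+O(\e),\qquad e^{\chi_1}\Gamma_bb_r=D_+\chi_2+O(\e).
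$$
Thus $\Upsilon=e^{\chi_1}a_r+\chi_2/r$ satisfies
$$
D_+\Upsilon=-\mu_ae^{-\chi_1}\Upsilon^2+O(\e|\Upsilon|+\e^2)\le-\frac\beta4\Upsilon^2+C\e^2 .
$$
The outgoing characteristic from $(t_1,r_1)$ stays in $\mathcal D$ until $t_2$, and initially $\Upsilon\le-\kappa A\e$. If $A$ is large, then $D_+\Upsilon\le-\beta\Upsilon^2/8$ along it. So $\Upsilon\to-\infty$ within time $16/(A\e)$. For $A>16/\theta$ this contradicts $T_\e>t_2$.
\end{proof}

\section{Global Solution}\label{sec:global}

We begin by showing that the threshold condition places $G$ in $\Sigma_R$. The integrals $I_1,I_2$ below are conserved by the reduced Ostrovsky equation \cite{GP14}. Here we have at first no decay estimate for $I_2$, but the product $I_1I_2$ decays.

\begin{proposition}\label{prop:sub}
If $3\p_y^3G\le1$, then $G\in\Sigma_R$ for every $R>0$.
\end{proposition}

\begin{proof}
By \eqref{key}, $m>0$ for $\tau>R$. Taylor's formula and $v_{yy}\le1/3$ give
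$$
v(y-3v_y(y))\le v(y)-\tfrac32v_y(y)^2 .
$$
So $v_y^2\le\frac43\|v\|_\infty$, and $\tau_*=\infty$ by Lemma \ref{lem:profile}.

At $\tau=R+1$ the function $m$ lies between two positive constants on $\R\times\Sp$. For $\tau\ge R+1$ define
$$
I_1=\int q(m)\,dy,\qquad I_2=\int m^{-7/3}m_y^2\,dy,\qquad q(m)=\frac23+\frac m3-m^{1/3}.
$$
The function $q$ is strictly convex and vanishes to second order at $m=1$. All bounds below are uniform in $\omega$. From \eqref{odes} and $3z_y=1-m$,
$$
(m_y)'=-4zm_y+m(m-1)-m_y/\tau .
$$
Also $q-3mq_m=\frac23(1-m)=2z_y$. Writing $q_2=m^{-7/3}m_y^2$, we find
\begin{align*}
\p_\tau q+(vq)_y&=(z^2)_y-\frac{(m-1)q_m}\tau,\\
\p_\tau q_2+(vq_2)_y&=2m^{-4/3}(m-1)m_y+\Big(\frac13-\frac7{3m}\Big)\frac{q_2}\tau .
\end{align*}
The first term on each right-hand side is a $y$-derivative and integrates to zero. Hence
\begin{equation}\label{Iode}
\tau\frac{dI_1}{d\tau}=-\int(m-1)q_m\,dy,\qquad\tau\frac{dI_2}{d\tau}=\int\Big(\frac13-\frac7{3m}\Big)q_2\,dy .
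\end{equation}
By convexity $(m-1)q_m\ge q$. So $I_1\le C\tau^{-1}$ and $I_2\le C\tau^{1/3}$. By the Cauchy-Schwarz inequality, at every point,
$$
\Big|\int_1^m\sqrt{q(s)}\,s^{-7/6}ds\Big|\le\sqrt{I_1I_2}\le C\tau^{-1/3}.
$$
The left-hand side is at least a constant times $\min\{(m-1)^2,1\}$. Thus $|m-1|\le C\tau^{-1/6}$ for large $\tau$. For such $\tau$, \eqref{Iode} improves to
$$
\tau\frac{dI_i}{d\tau}\le(-2+C\tau^{-1/6})I_i,\qquad i=1,2 .
$$
It follows that $I_1+I_2\le C\tau^{-2}$, which means that $w_{yy}$ and $w_{yyy}$ are bounded in $L^2_y$. Since $\|w\|_{L^2_y}$ is conserved, $G\in\Sigma_R$.
\end{proof}

\begin{lemma}\label{lem:allnorms}
If $G\in\Sigma_R$, then $\sup_{\tau\ge R}\|w(\tau)\|_{H^s(\R\times\Sp)}<\infty$ for every $s$.
\end{lemma}

\begin{proof}
All norms are in $y$, and all bounds are uniform in $\omega$. Suppose that $f_\tau-\p_y^{-1}f=f_1/\tau$, with $f$ and $f_1$ bounded in $H^{s+1}$. By \eqref{str3} and Duhamel's formula, $f$ is bounded in $L^5([T,2T];W^{s,\infty})$ uniformly in $T\ge R$. H\"older's inequality and summation over $T=2^iR$ give
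\begin{equation}\label{gain}
\int_R^\infty\|f\|_{W^{s,\infty}}\frac{d\tau}\tau\le C\sum_{i\ge0}(2^iR)^{-1/5}<\infty .
\end{equation}
Apply this to $f=w$ with $s=1$. Then $\int\|v_y\|_\infty d\tau<\infty$, and by \eqref{wenergy} $w$ is bounded in every $H^s$. Hence \eqref{gain} holds for $f=w$ and every $s$.

We continue by induction on $|\alpha|$. For $f=\Omega^\alpha w$, equation \eqref{ang} gives
$$
\frac d{d\tau}\|f\|_{H^s}\le\frac C\tau\Big(\|w\|_{W^{s+1,\infty}}\|f\|_{H^s}+\sum\|\Omega^{\alpha'}w\|_{W^{s+1,\infty}}\|\Omega^{\alpha''}w\|_{H^{s+1}}\Big).
$$
So $f$ is bounded in every $H^s$, and then it satisfies \eqref{gain} for every $s$.
\end{proof}

We can now prove the first two theorems.

\medskip
\noindent\textit{Proof of Theorem \ref{thm:red}:}
The first assertion follows from Corollary \ref{cor:finite}. The second then follows from Proposition \ref{prop:radial}.

Let $G\in\Sigma_R$. By Lemma \ref{lem:allnorms}, $A_*=1+\sup_{\tau\ge R}\|w\|_{H^7}$ is finite. We write $C_*$ for constants that depend only on $A_*$ and $P$. We will choose $M$, then $\tau_1$, then $\e$. Assume \eqref{boot}, and let $\bar t=\min\{t^*,2\tau_1/\e\}$.

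If $\e$ is small depending on $M$ and $\tau_1$, then Propositions \ref{prop:decay} and \ref{prop:approx} give $\int_{t_0}^{t^*}B_1\,dt\le1$ and
$$
\|U\|_{X^7}\le C_*\e^{3/2},\qquad|n|\le\tfrac12\qquad\text{on }[t_0,\bar t\,].
$$
Let $[t_1,t_2]\subset[t_0,\bar t\,]$ with $t_2\le2t_1$. By \eqref{split}, $\int_{t_1}^{t_2}B\,dt\le C_*$. Then $\int_{t_1}^{t_2}\|F\|_{X^6}dt\le C_*\e^{3/2}$ by \eqref{Fb}. Hence \eqref{Sint} bounds $\int_{t_1}^{t_2}S\,dt/t$ by $C_*(\e t_1)^{-1/5}$. Summing over $t_1=2^it_0$, we get
$$
C_0\int_{t_0}^{\bar t}\frac St\,dt\le M_0:=C_*R^{-1/5}.
$$
The number $M_0$ is independent of $M$ and $\tau_1$. We fix $M=M_0+3$.

If $t^*>\bar t$, then \eqref{Sint}, Lemma \ref{lem:high} and \eqref{boot} give
$$
C_0\int_{\bar t}^{t^*}\frac St\,dt\le C(M)\,\tau_1^{-1/5},
$$
with $C(M)$ independent of $\tau_1$. We fix $\tau_1$ so that this is at most $1$. For small $\e$ we conclude that
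$$
\int_{t_0}^{t^*}B\,dt\le M_0+2<M .
$$
By continuity, \eqref{boot} holds for every $t^*<T_\e$. Thus $T_\e=\infty$, and \eqref{unif} follows. By Lemma \ref{lem:high}, $F\in L^1([t_0,\infty);H^s)$ for every $s$. So $e^{it\Lambda}V(t)$ converges in $H^s$, and the solution scatters. \qed

\medskip
\noindent\textit{Proof of Theorem \ref{thm:main}:}
The two forms of \eqref{CT} agree because $\p_r^2(u_0\cdot\omega)=\p_r^3\psi_0=\kappa\p_y^3G$. The first part follows from Proposition \ref{prop:sub} and Theorem \ref{thm:red}.

For the second part, take $R_0,s_1$ from Proposition \ref{prop:break}, and put $s_0=2s_1+3$. For $R\ge R_0$ and $\tau_1<\tau_*$, Corollary \ref{cor:finite} gives
$$
\liminf_{\e\to0}\int_{t_0}^{2\tau_1/\e}\|\nabla u\|_\infty\,dt\ge2\kappa\int_R^{\tau_1}\|v_y\|_{L^\infty(\R\times\Sp)}\,d\tau .
$$
By \eqref{cont}, the right-hand side tends to infinity as $\tau_1\to\tau_*$. This proves \eqref{ampl}. If $G$ is independent of $\omega$, then Theorem \ref{thm:red} gives $\e(T_\e-t_0)\to2(\tau_*-R)<s_0$. \qed

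\section{The case of small $R$}\label{sec:small}

When $R$ is small, the pulse first steepens like a spherical sound wave, and dispersion sets in only when $\tau$ is of order one. The question is whether the pulse survives until then.

\medskip
\noindent\textit{Proof of Theorem \ref{thm:small}:}
Put $\ell=\ln(1/R)$, $\hat w=\ell w$ and $s=\ell^{-1}\ln(\tau/R)$. Then $\hat w(R)=\p_yG_1$, and $s$ runs over $[0,1]$ as $\tau$ runs over $[R,1]$. Constants below are independent of $R$ and $\omega$. By \eqref{supb} and Gronwall's lemma, $|\hat w|\le C_1$ for $\tau\le1$, as long as the profile exists.

Along a characteristic,
$$
(\hat w_y)'=-\frac{\hat w_y^2}{\ell\tau}+\hat w .
$$
Fix a small $\tau_0\in(0,1)$ and let $\delta=C_1\tau_0$. For $\tau\le\tau_0$, the function $\varphi=-\hat w_y+\int_R^\tau\hat w$ satisfies
$$
\frac{d\varphi}{ds}=(\varphi+\vartheta)^2,\qquad|\vartheta|\le\delta,\qquad\varphi|_{s=0}=-\p_y^2G_1 .
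$$
Note that $s(\tau_0)\to1$ as $R\to0$.

Suppose that $\min\p_y^2G_1<-1$. Choose $\tau_0$ so that $\varphi(0)-\delta>1$ on some characteristic. There $d(\varphi-\delta)/ds\ge(\varphi-\delta)^2$, so $\varphi$ cannot stay finite up to $s=1/(\varphi(0)-\delta)<1$. Hence $\tau_*\le\tau_0$ for small $R$.

Suppose that $\min\p_y^2G_1>-1$. Choose $\tau_0$ so that $\varphi_1=\max\{\varphi,0\}+\delta$ has initial supremum less than one. Then $d\varphi_1/ds\le\varphi_1^2$, and $\varphi$ is nondecreasing. So $|\hat w_y|\le C$ up to $\tau_0$, and $\tau_*>\tau_0$. Since $\int\|v_y\|_\infty d\tau=\int\|\hat w_y\|_\infty ds$, estimate \eqref{wenergy} gives $\|w(\tau_0)\|_{H^3_y}\le C/\ell$. For $\tau\ge\tau_0$ let
$$
I(\tau)=\int_{\tau_0}^\tau\|w\|_{W^{1,\infty}_y}\frac{d\tau'}{\tau'} .
$$
As long as $I\le1$, we have $\|w\|_{H^3_y}\le C/\ell$ and $\|\tau^{-1}ww_y\|_{L^1_\tau H^2_y}\le C/\ell$. By \eqref{str3} and H\"older's inequality, $I\le C\tau_0^{-1/5}/\ell$, which is less than $1/2$ for small $R$. By continuity $I\le1$ on $[\tau_0,\tau_*)$. Hence $\tau_*=\infty$ and $G\in\Sigma_R$.

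The conclusions for \eqref{EP} follow from Theorem \ref{thm:red}. \qed

\section{Final remarks}\label{sec:final}

Both the pressure and the electric force are needed for the subcritical region found here. Without pressure, global spherically symmetric solutions in three dimensions are exceptional \cite{CS23,R23}. Without the electric force, the right-hand side of \eqref{weq} is absent and every nonzero profile breaks. When both are present, the threshold involves one more derivative than in the pressureless theory. In particular, \eqref{CT} allows $G_{yy}$ to be arbitrarily negative.

The proof of global existence uses the special form \eqref{data} only through Lemma \ref{lem:data} and the finiteness of $\|xV(t_0)\|_{H^s}$. It therefore applies to any irrotational data with these properties, and the last bound in that lemma may be relaxed to $o(\e^{3/2})$.

Three questions are left open. First, we expect every supercritical pulse to form a shock when $R$ is large, but without symmetry we have proved only \eqref{ampl}. Second, our $\e_0$ is not uniform as $R\to\infty$ or $R\to0$. Third, in two dimensions the factor $\tau^{-1}$ in \eqref{weq} becomes $\tau^{-1/2}$, and the Strichartz estimates used here no longer suffice.

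\end{document}
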